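\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sym}{sym}

\title{A Korn-type inequality at a fixed separation and the equality of
longitudinal and transverse scaling exponents in turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Korn-type inequality that involves a single length. For $1<p<\infty$, the projected differences of a vector field over pairs of points at distance exactly $r$ control its full $L^p$ modulus of continuity at scale $r$, with a constant independent of $r$. The inequality holds in the whole space and, modulo rigid motions and for small $r$, in bounded Lipschitz domains. It implies the nonlocal Korn inequality for every radial kernel. As an application we answer a question that has been debated in the theory of turbulence since the 1990s, namely whether longitudinal and transverse structure functions can have different scaling exponents. For every homogeneous random field and every order $p>1$, the two structure functions are comparable at each separation, with a constant that depends only on $p$. Their exponents are therefore equal. For incompressible fields, the positive and negative parts of the longitudinal increment also have this exponent. For $0<p\le1$ the longitudinal and transverse exponents agree whenever one of them is less than $p$.
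\end{abstract}

\section{Introduction and statement of main results}

Let $d\ge2$, let $U\subset\R^d$ be open, and let $u:U\to\R^d$ be a Borel vector field. The \emph{projected difference} of $u$ at two distinct points of $U$ is
\[
\cD u(x,y)=\big(u(y)-u(x)\big)\cdot\frac{y-x}{|y-x|}.
\]
The full difference $\delta_hu(x)=u(x+h)-u(x)$ is defined on $U_h=\{x\in U:x+h\in U\}$. Let $\sigma$ be the uniform probability measure on $\Sph$. For $r>0$ we compare the two quantities
\[
G_ru(x)=\int_{\Sph}|\cD u(x,x+r\omega)|\,\one_U(x+r\omega)\dd\sigma(\omega),
\qquad
m_p(u,r)=\sup_{|h|\le r}\|\delta_hu\|_{L^p(U_h)}.
\]
Minkowski's inequality gives $\|G_ru\|_{L^p(U)}\le m_p(u,r)$ for $p\geq 1$. The left side sees one component of the difference at one distance, while the right side sees all components at all distances up to $r$. For smooth $u$, the limit of $r^{-1}G_ru$ as $r\to0$ is comparable to $|e(u)|$, where $e(u)=\frac12(\nabla u+\nabla u^T)$. A reverse inequality that is uniform in $r$ therefore contains the classical Korn inequality.

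We prove this reverse inequality. Our motivation comes from fluid mechanics, where $\cD u$ is called the longitudinal velocity increment. It has long been asked whether its moments scale in $r$ in the same way as the moments of the other components of $\delta_hu$.

The idea that projected differences control full differences comes from the fractional Korn inequality, in which the $p$th powers of both are integrated against $|x-y|^{-d-sp}$. That inequality was proved by Mengesha \cite{M19} in a half-space for $p=2$, and by Scott and Mengesha \cite{SM19} in $\R^d$. Mengesha and Scott \cite{MS22} then proved it for compactly supported fields in bounded $C^1$ domains, and their paper is our starting point. Boundary conditions were removed in \cite{HMMS}, and uniform domains were treated in \cite{ADDLO}. See \cite{MS26} for recent work on Lipschitz domains, and \cite{H26,HM26,S26} for other singular weights and for nonlinear versions. These papers concern seminorms in which the distance $|x-y|$ is integrated against a kernel. As far as we know, no estimate at a fixed distance has been available for $p\ne2$.

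For a bounded domain $\Omega$, let $\Pi$ be the $L^2(\Omega)$-orthogonal projection onto the infinitesimal rigid motions $x\mapsto Ax+b$, $A^T=-A$. It is bounded on every $L^p(\Omega;\R^d)$.

\begin{theorem}[Korn's inequality at a fixed separation for Lipschitz domains]\label{thm:bounded}
Let $d\ge2$ and $1<p<\infty$, and let $\Omega\subset\R^d$ be a bounded Lipschitz domain. There exist $r_0=r_0(\Omega)\in(0,1]$ and $C=C(p,\Omega)$ such that for all $u\in L^p(\Omega;\R^d)$ and $0<r\le r_0$,
\[
r\,\|u-\Pi u\|_{L^p(\Omega)}+m_p(u-\Pi u,r)\le C\,\|G_ru\|_{L^p(\Omega)}.
\]
\end{theorem}

Some restriction on $r$ is needed, since $G_ru=0$ when $r$ exceeds the diameter of $\Omega$. Integration in $r$ gives the nonlocal Korn inequality for an arbitrary radial kernel, with a constant independent of the kernel (Corollary \ref{cor:kernels}). No monotonicity, doubling or singularity of the kernel is required. General radial kernels were explicitly left aside in \cite{MS22}.

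As in \cite{MS22}, we work first on epigraphs and then pass to bounded domains by a partition of unity. An \emph{epigraph} is a set $D=\{(x',x_d):x_d>f(x')\}$ with $f:\R^{d-1}\to\R$ Lipschitz. Throughout the paper we write $\bar p=\max\{p,p/(p-1)\}$.

\begin{theorem}[Korn's inequality at a fixed separation for epigraphs]\label{thm:epi}
Let $d\ge2$ and $1<p<\infty$. Let $D$ be $\R^d$ or an epigraph with Lipschitz constant at most $M$. Then for all $u\in L^p(D;\R^d)$ and all $r>0$,
\[
m_p(u,r)\le C\,\|G_ru\|_{L^p(D)}.
\]
For an epigraph $C=C(d,p,M)$, and for $D=\R^d$ one can take $C=C(d)\bar p$.
\end{theorem}

The strategy of \cite{MS22} is to replace $u$ by an auxiliary field to which a known Korn inequality applies. There the auxiliary field is an extension of Nitsche's type \cite{Nitsche}: a signed combination of reflected copies of $u$, with coefficients chosen so that its projected differences can be estimated. Our proof also uses an auxiliary field, namely a signed combination of averages of translates of $u$.

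\begin{proposition}\label{prop:aux}
Let $d\ge2$ and let $\Gamma\subset\R^d$ be a nonempty open convex cone. There exist $L>0$, a function $\kappa\in C_c^\infty(\Gamma\cap B_L)$, and a finite positive measure $\nu$ supported in $\overline\Gamma\cap B_L$, with the following property. Let $D$ be an open set with $D+\overline\Gamma\subset D$, let $u\in L^1_{\rm loc}(D;\R^d)$ be Borel, and let $r>0$. Then $v(x)=\int u(x+ry)\kappa(y)\dd y$ satisfies
\begin{equation}\label{eq:aux}
|u(x)-v(x)|+r\,|e(v)(x)|\le\int G_ru(x+ry)\dd\nu(y)\qquad\text{for all }x\in D.
\end{equation}
\end{proposition}

Since the averaging takes place in a cone, neither a boundary condition nor a small Lipschitz constant is needed. Combinations of iterated averages in a cone are a classical device for moduli of smoothness \cite{JS}, and convolutions of segments are the box splines of \cite{dBHR}. The new point is that both terms on the left of \eqref{eq:aux} are bounded by projected differences of one length.

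We turn to the application. A \emph{homogeneous field} is a jointly measurable random field $u:\R^d\to\R^d$ such that, for each $h$, the law of $(u(x),u(x+h))$ does not depend on $x$. It is \emph{incompressible} if almost surely $\operatorname{div}u=0$ in distributions. Any periodic field becomes homogeneous after a uniformly random translation. The expectation $\E$ is then the spatial average, and it may also include an average in time. With $\mathrm{d}Q$ the Haar probability measure on $O(d)$, the longitudinal and transverse \emph{structure functions} of order $p>0$ are
\begin{align*}
S_p^\parallel(r)&=\int_{O(d)}\E\,\big|\big(u(rQe_1)-u(0)\big)\cdot Qe_1\big|^p\dd Q,\\
S_p^\perp(r)&=\int_{O(d)}\E\,\big|\big(u(rQe_1)-u(0)\big)\cdot Qe_2\big|^p\dd Q.
\end{align*}
For isotropic fields the average over $Q$ can be omitted. We define $S_p^+$ and $S_p^-$ by replacing the absolute value in $S_p^\parallel$ with the positive and the negative part, so that $S_p^\parallel=S_p^++S_p^-$.

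In turbulent flows one observes power laws $S_p^\parallel(r)\sim r^{\zeta_p^\parallel}$ and $S_p^\perp(r)\sim r^{\zeta_p^\perp}$ over a range of $r$ that widens with the Reynolds number \cite{Frisch}. The question is whether $\zeta_p^\parallel=\zeta_p^\perp$. For $p=2$ and incompressible isotropic fields this follows from an identity of von K\'arm\'an and Howarth \cite{KH}. No such identity is available for the absolute moments of other orders.

Experiments and simulations have repeatedly given smaller transverse exponents at high orders \cite{BP97,CSNC,DTS,GFN}. In the simulations of \cite{ISY} the transverse exponents level off near $2$, while the longitudinal ones continue to grow over the measured orders; see also \cite{BS23}. On the other hand, symmetry arguments suggest equality \cite{LPP,BiP}, and so does an approximate relation proposed in \cite{GHP}. These arguments are not proofs. The possibility that $S_p^+$ and $S_p^-$ scale differently is discussed in \cite{VS,SVB}. In the mathematical literature, Drivas \cite{Drivas} passes from longitudinal to full increments at the order $p=2$.

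\begin{theorem}[Comparability of structure functions]\label{thm:sf}
Let $d\ge2$ and $1<p<\infty$, and let $u$ be a homogeneous field with $\E|u(0)|^p<\infty$.
\begin{enumerate}
\item[(a)] There is an absolute constant $C$ such that for every $r>0$,
\begin{equation}\label{eq:sf}
(C\bar p)^{-p}\,S_p^\parallel(r)\le S_p^\perp(r)\le(C\bar p)^p\,S_p^\parallel(r).
\end{equation}
\item[(b)] If $u$ is incompressible, then for every $r>0$,
\begin{equation}\label{eq:onesided}
\sup_{|h|\le r}\E|u(h)-u(0)|^p\le\big(C(d)\bar p\big)^p\min\{S_p^+(r),S_p^-(r)\}.
\end{equation}
In particular $S_p^\parallel$, $S_p^\perp$, $S_p^+$ and $S_p^-$ are all comparable.
\end{enumerate}
\end{theorem}

The theorem assumes neither isotropy, nor a power law, nor an equation of motion. In particular its constants do not depend on the Reynolds number. Comparability at each separation fails for $p\le1$. The next estimate, which also uses larger separations, holds at all orders.

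\begin{theorem}[An estimate for all orders]\label{thm:all}
Let $d\ge2$, $0<p<\infty$ and $q=\min\{p,1\}$, and let $u$ be a homogeneous field with $\E|u(0)|^p<\infty$. Then for every $r>0$,
\begin{equation}\label{eq:all}
S_p^\perp(r)^{q/p}\le7\sum_{j=0}^\infty2^{-jq}\,S_p^\parallel(2^jr)^{q/p}.
\end{equation}
The same inequality holds with $\parallel$ and $\perp$ exchanged.
\end{theorem}

To state the consequence for exponents, consider a family $\mathcal U$ of homogeneous fields with $\sup_{u\in\mathcal U}\E|u(0)|^p<\infty$. Let each $u$ come with an inner scale $\eta_u\in[0,1)$. One may think of Navier--Stokes flows indexed by the viscosity, with $\eta_u$ the dissipation length. For $\bullet\in\{\parallel,\perp,+,-\}$ put
\[
\zeta_p^\bullet=\sup\Big\{\zeta\ge0:\ \sup_{u\in\mathcal U}\ \sup_{\eta_u<r\le1}r^{-\zeta}S_p^\bullet(r)<\infty\Big\}.
\]

\begin{corollary}[Equality of the exponents]\label{cor:exp}
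If $1<p<\infty$, then $\zeta_p^\parallel=\zeta_p^\perp$. For incompressible fields this number also equals $\zeta_p^+$ and $\zeta_p^-$. If $0<p\le1$, then $\min\{\zeta_p^\parallel,p\}=\min\{\zeta_p^\perp,p\}$.
\end{corollary}

The measured exponents of low order are close to $p/3$, so the truncation at $p$ does not affect them. For $p>1$ the choice of definition is immaterial. Indeed, by \eqref{eq:sf} the mean slopes of $\log S_p^\parallel$ and $\log S_p^\perp$ against $\log r$ over any interval $[a,b]$ differ by at most
\[
\frac{2p\log(C\bar p)}{\log(b/a)}.
\]
A measured gap must therefore close as the scaling range widens. This bound is too weak to conflict with data over the ranges now accessible. We also make no claim about the values of the exponents, about signed odd moments, or about negative orders.

Part of Corollary \ref{cor:exp} is implicit in the fractional Korn inequality. For a single field in $L^p(\R^d)$, $1<p<\infty$, with no inner scale, the exponent of the full increment is $p$ times the critical fractional order of differentiability (compare \cite{Eyink}). Hence \cite{SM19} gives $\zeta_p^\perp\ge\zeta_p^\parallel$ in that setting. This observation led to the present work. It does not give a comparison at a given separation, the one-sided estimate \eqref{eq:onesided}, or the orders $p\le1$.

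Section \ref{sec:epi} contains the proofs of Proposition \ref{prop:aux} and Theorem \ref{thm:epi}. Section \ref{sec:bounded} treats bounded domains and general kernels. Section \ref{sec:app} proves the results on structure functions and deduces a one-sided criterion for energy conservation in the Euler equations. The appendix contains a lemma on random walks and examples showing that the results are sharp.

\section{Korn's inequality at a fixed separation for epigraphs}\label{sec:epi}

Most of this section is devoted to Proposition \ref{prop:aux}. Fix $\Gamma$, $D$ and $u$ as in its statement, and put $\Sigma=\Gamma\cap\Sph$. The hypothesis on $D$ is invariant under dilations, so it is enough to treat $r=1$. We write $G=G_1u$. Until the proposition is proved, constants, kernels and measures do not depend on $D$ or $u$.

Let $\tau_hu(x)=u(x+h)$. For a function or a finite measure $k$ with compact support in $\overline\Gamma$, put $k\star u=\int\tau_yu\dd k(y)$. Then $(k*l)\star u=k\star(l\star u)$. We will use the inclusions $\overline\Gamma+\overline\Gamma\subset\overline\Gamma$ and $\Gamma+\overline\Gamma\subset\Gamma$. The first lemma provides an average of $u$ whose symmetric gradient is controlled by $G$.

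\begin{lemma}\label{lem:strain}
There exist $R>0$, $C>0$ and a probability density $k\in C_c^\infty(\Gamma\cap B_R)$ such that
\[
|e(k\star u)(x)|\le C\int_{\Gamma\cap B_R}G(x+y)\dd y\qquad\text{for all }x\in D.
\]
\end{lemma}

\begin{proof}
A quadratic form that vanishes on $\Sigma$ is zero. We can therefore choose $\omega_1,\dots,\omega_n\in\Sigma$ such that the matrices $\omega_i\otimes\omega_i$ span the symmetric matrices. For every symmetric $E$ and every $Q\in O(d)$ we then have
\begin{equation}\label{eq:span}
|E|=|Q^TEQ|\le C\sum_{i=1}^n|EQ\omega_i\cdot Q\omega_i|.
\end{equation}
Let $\mathcal Q$ be the set of $Q\in O(d)$ such that $Q\omega_i\in\Sigma$ for all $i$. It is an open neighborhood of the identity, so its Haar measure $|\mathcal Q|$ is positive.

Fix a probability density $\phi\in C_c^\infty(\Gamma\cap B_1)$, and let $\beta_\omega$ be the uniform probability measure on the segment from $0$ to $\omega$. Define
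\[
k_Q=\phi*\beta_{Q\omega_1}*\dots*\beta_{Q\omega_n},
\qquad
k=\frac1{|\mathcal Q|}\int_{\mathcal Q}k_Q\dd Q,
\qquad R=n+1.
\]
Then $k$ is a smooth probability density supported in $(\supp\phi+\overline\Gamma)\cap B_R\subset\Gamma\cap B_R$. For $Q\in\mathcal Q$, let $k_{Q,i}$ be the convolution defining $k_Q$ with the factor $\beta_{Q\omega_i}$ omitted. It satisfies $0\le k_{Q,i}\le\|\phi\|_{L^\infty}\one_{\Gamma\cap B_R}$.

For smooth $w$ we have $\partial_\omega(\beta_\omega\star w)=\delta_\omega w$ and $e(w)\omega\cdot\omega=\partial_\omega w\cdot\omega$. Since $k_Q\star u=\beta_{Q\omega_i}\star(k_{Q,i}\star u)$, it follows that
\[
e(k_Q\star u)(x)\,Q\omega_i\cdot Q\omega_i=\int k_{Q,i}(y)\,\cD u(x+y,x+y+Q\omega_i)\dd y.
\]
All points that appear here lie in $D$. We use \eqref{eq:span}, average over $\mathcal Q$, and then enlarge $\mathcal Q$ to $O(d)$:
\[
|e(k\star u)(x)|\le C\sum_{i=1}^n\int_{\Gamma\cap B_R}\int_{O(d)}|\cD u(x+y,x+y+Q\omega_i)|\,\one_D(x+y+Q\omega_i)\dd Q\dd y.
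\]
The inner integral equals $G(x+y)$, because $Q\omega_i$ has law $\sigma$.
\end{proof}

The second lemma rests on the fact that difference operators commute. For unit vectors $c_1,\dots,c_d$, the component of $\delta_{c_1}\cdots\delta_{c_d}u$ along any one $c_i$ is a signed sum of projected differences of length one. If the $c_i$ form a basis, these components determine the whole vector. Steps of arbitrary length are reduced to unit steps by a random walk.

\begin{lemma}\label{lem:mixed}
For every $R>0$ there is a finite positive measure $\nu_1$ with compact support in $\overline\Gamma$ such that
\[
\int_{(\Gamma\cap B_R)^d}|\delta_{h_1}\cdots\delta_{h_d}u(x)|\dd h_1\cdots\mathrm{d}h_d\le\int G(x+y)\dd\nu_1(y)\qquad\text{for all }x\in D.
\]
\end{lemma}

\begin{proof}
Choose $d$ linearly independent vectors in $\Sigma$. Around them choose open caps $\Sigma_1,\dots,\Sigma_d\subset\Sigma$ so small that
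\begin{equation}\label{eq:basis}
|z|\le C\sum_{i=1}^d|z\cdot c_i|\qquad\text{for all }z\in\R^d\text{ and all }c_i\in\Sigma_i\cup(-\Sigma_i).
\end{equation}
Let $c_{i,j}$, for $1\le i\le d$ and $1\le j\le2N$, be independent random vectors. We take $c_{i,j}$ uniform on $\Sigma_i$ if $j\le N$, and uniform on $-\Sigma_i$ if $j>N$. Put
\[
s_{i,0}=0,\qquad s_{i,j}=c_{i,1}+\dots+c_{i,j},\qquad H_i=s_{i,2N}.
\]
By Lemma \ref{lem:walk} we can fix $N$ so that the law of each $H_i$ dominates a positive multiple of Lebesgue measure on $B_R$. Let $\mathcal A$ be the event that $H_i\in\Gamma$ for all $i$. Since the $H_i$ are independent, the integral to be estimated is at most
\begin{equation}\label{eq:expect}
C\,\E\big[\one_{\mathcal A}\,|\delta_{H_1}\cdots\delta_{H_d}u(x)|\big].
\end{equation}

On $\mathcal A$ every $s_{i,j}$ lies in $\overline\Gamma$. This is clear for $j\le N$. For $j>N$ it follows from $s_{i,j}=H_i+\sum_{l>j}(-c_{i,l})$. On $\mathcal A$ we may therefore telescope each difference without leaving $D$:
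\[
\delta_{H_1}\cdots\delta_{H_d}u(x)=\sum_{j_1,\dots,j_d=1}^{2N}z_{j_1\dots j_d},
\qquad
z_{j_1\dots j_d}=\Big[\prod_{i=1}^d\big(\tau_{s_{i,j_i}}-\tau_{s_{i,j_i-1}}\big)\Big]u(x).
\]
Fix one term $z=z_{j_1\dots j_d}$. By \eqref{eq:basis} it is enough to estimate $z\cdot c$ with $c=c_{m,j_m}$, for each $m\in\{1,\dots,d\}$. Expanding the factors with $i\ne m$ shows that $z\cdot c$ is a signed sum of the $2^{d-1}$ numbers
\[
\cD u(x+Y,x+Y+c),\qquad\text{where}\quad Y=s_{m,j_m-1}+\sum_{i\ne m}s_{i,l_i},\quad l_i\in\{j_i-1,j_i\}.
\]
Each such $Y$ is independent of $c$, and the law of $c$ is at most $C\sigma$. On $\mathcal A$ we have $Y\in\overline\Gamma$ and $x+Y+c\in D$. Consequently
\begin{align*}
\E\big[\one_{\mathcal A}\,|\cD u(x+Y,x+Y+c)|\big]
&\le\E\big[\one_{\overline\Gamma}(Y)\,\one_D(x+Y+c)\,|\cD u(x+Y,x+Y+c)|\big]\\
&\le C\,\E\big[\one_{\overline\Gamma}(Y)\,G(x+Y)\big].
\end{align*}
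Only finitely many random vectors $Y$ occur, and they are bounded. Let $\nu_1$ be a large multiple of the sum of their laws, restricted to $\overline\Gamma$. Then \eqref{eq:expect} is at most $\int G(x+y)\dd\nu_1(y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aux}]
Take $k$ and $R$ from Lemma \ref{lem:strain}, and write $Kw=k\star w$. Define
\[
v=u-(I-K)^du=\sum_{j=0}^{d-1}(I-K)^jKu.
\]
Thus $v=\kappa\star u$, where $\kappa=\sum_{j=1}^d(-1)^{j-1}\binom dj k^{*j}$ belongs to $C_c^\infty(\Gamma)$. Since $K-I=\int k(h)\,\delta_h\dd h$, Lemma \ref{lem:mixed} gives
\[
|u-v|\le\|k\|_{L^\infty}^d\int_{(\Gamma\cap B_R)^d}|\delta_{h_1}\cdots\delta_{h_d}u|\dd h_1\cdots\mathrm{d}h_d\le C\,\nu_1\star G.
\]
Since $K$ commutes with derivatives and $k\ge0$, Lemma \ref{lem:strain} gives
\[
|e(v)|\le\sum_{j=0}^{d-1}(I+K)^j|e(Ku)|\le C\sum_{j=0}^{d-1}(I+K)^j\big(\one_{\Gamma\cap B_R}\star G\big).
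\]
The sum of the two right-hand sides has the form $\nu\star G$, with $\nu$ a finite positive measure of compact support in $\overline\Gamma$. This is \eqref{eq:aux} for $r=1$. For general $r$, apply it to $u(r\,\cdot)$ on $r^{-1}D$.
\end{proof}

We will apply the classical Korn inequality to $v$, and we recall the forms that we need. Let $1<p<\infty$. The identity $\Delta v=2\operatorname{div}e(v)-\nabla\operatorname{tr}e(v)$ and the Calder\'on--Zygmund estimate \cite[Chapter II]{Stein} give
\begin{equation}\label{eq:kornRd}
\|\nabla v\|_{L^p(\R^d)}\le C(d)\,\bar p\,\|e(v)\|_{L^p(\R^d)}\qquad\text{for }v\in W^{1,p}(\R^d;\R^d).
\end{equation}
If $U$ is a bounded John domain and $(\nabla v)_U$ is the mean of $\nabla v$ over $U$, then
\begin{equation}\label{eq:kornJohn}
\|\nabla v-(\nabla v)_U\|_{L^p(U)}\le C\,\|e(v)\|_{L^p(U)}\qquad\text{for }v\in W^{1,p}(U;\R^d).
\end{equation}
Here $C$ depends only on $d$, $p$ and the scale-invariant John constant of $U$; see \cite{ADM,DRS}.

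\begin{proof}[Proof of Theorem \ref{thm:epi}]
The cone $\Gamma=\{h:h_d>M|h'|\}$ satisfies $D+\overline\Gamma\subset D$. If $D=\R^d$ we take $M=1$. Let $v$ be given by Proposition \ref{prop:aux}. It belongs to $W^{1,p}(D;\R^d)$, because $\kappa$ is smooth and $u\in L^p$. By \eqref{eq:aux} and Minkowski's inequality,
\begin{equation}\label{eq:Kfun}
\|u-v\|_{L^p(D)}+r\,\|e(v)\|_{L^p(D)}\le C(d,M)\,\|G_ru\|_{L^p(D)}.
\end{equation}

Let $x\in D_h$ and $t=(M+1)|h|$. The polygonal path through $x$, $x+te_d$, $x+h+te_d$ and $x+h$ stays in $D$. Integrating $\nabla v$ along it gives $m_p(v,r)\le(2M+3)r\|\nabla v\|_{L^p(D)}$. Hence
\[
m_p(u,r)\le2\|u-v\|_{L^p(D)}+(2M+3)\,r\,\|\nabla v\|_{L^p(D)}.
\]
In view of \eqref{eq:Kfun}, it remains to bound $\|\nabla v\|_{L^p(D)}$ by $\|e(v)\|_{L^p(D)}$. For $D=\R^d$ this is \eqref{eq:kornRd}.

For an epigraph, apply \eqref{eq:kornJohn} on the sets $\{|x'|<n,\ 0<x_d-f(x')<n\}$, $n\in\mathbb N$, which exhaust $D$. They are uniformly bi-Lipschitz images of dilates of one cylinder, so their John constants are bounded in terms of $d$ and $M$. The means of $\nabla v$ over them tend to zero, because $\nabla v\in L^p(D)$. Fatou's lemma gives $\|\nabla v\|_{L^p(D)}\le C(d,p,M)\|e(v)\|_{L^p(D)}$.
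\end{proof}

\section{Korn's inequality at a fixed separation for Lipschitz domains}\label{sec:bounded}

We now prove Theorem \ref{thm:bounded}. The partition of unity is applied to the auxiliary fields and not to $u$. In this way no lower order term appears.

\begin{lemma}[Gluing the auxiliary fields]\label{lem:glue}
Let $\Omega$ be a bounded Lipschitz domain and let $1<p<\infty$. There exist $r_0\in(0,1]$ and $C$, depending only on $\Omega$, with the following property. For all $u\in L^p(\Omega;\R^d)$ and $0<r\le r_0$ there is $v\in W^{1,p}(\Omega;\R^d)$ with
\[
\|u-v\|_{L^p(\Omega)}+r\,\|e(v)\|_{L^p(\Omega)}\le C\,\|G_ru\|_{L^p(\Omega)}.
\]
\end{lemma}

\begin{proof}
Cover $\overline\Omega$ by finitely many open balls $V_j$ whose concentric doubles satisfy $\Omega\cap2V_j=D_j\cap2V_j$, where $D_j$ is $\R^d$ or a rotated epigraph. Choose $\varphi_j\in C_c^\infty(V_j)$ with $\sum_j\varphi_j=1$ on $\Omega$. Each $D_j$ admits a cone as in Proposition \ref{prop:aux}; let $L_j$ and $\nu_j$ be the corresponding number and measure. Choose $r_0\le1$ so that $(L_j+1)r_0$ is less than the radius of $V_j$ for all $j$.

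Let $u_j$ equal $u$ on $D_j\cap2V_j$ and zero on the rest of $D_j$. Let $v_j\in W^{1,p}(D_j;\R^d)$ be its auxiliary field at scale $r$. If $x\in\Omega\cap V_j$ and $y\in\supp\nu_j$, then $x+ry\in D_j$, and the closed ball of radius $r$ about this point lies in $2V_j$. Thus $x+ry\in\Omega$, and $G_ru_j(x+ry)$ computed in $D_j$ equals $G_ru(x+ry)$ computed in $\Omega$. By \eqref{eq:aux},
\begin{equation}\label{eq:local}
\|u-v_j\|_{L^p(\Omega\cap V_j)}+r\,\|e(v_j)\|_{L^p(\Omega\cap V_j)}\le C\,\|G_ru\|_{L^p(\Omega)}.
\end{equation}
Put $v=\sum_j\varphi_jv_j$. Since $\sum_j\nabla\varphi_j=0$ in $\Omega$,
\[
u-v=\sum_j\varphi_j(u-v_j),
\qquad
e(v)=\sum_j\varphi_je(v_j)+\sum_j\sym\big((v_j-u)\otimes\nabla\varphi_j\big).
\]
The lemma follows from \eqref{eq:local} and $r\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Take $v$ from Lemma \ref{lem:glue} and let $w=v-\Pi v$. The symmetric part of $(\nabla v)_\Omega$ is the mean of $e(v)$. Hence \eqref{eq:kornJohn} and Poincar\'e's inequality give
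\[
\|w\|_{W^{1,p}(\Omega)}\le C\|e(v)\|_{L^p(\Omega)}\le Cr^{-1}\|G_ru\|_{L^p(\Omega)}.
\]
After extending $w$ to a field in $W^{1,p}(\R^d;\R^d)$ of comparable norm, we obtain
\[
r\|w\|_{L^p(\Omega)}+m_p(w,r)\le C\|G_ru\|_{L^p(\Omega)}.
\]
The remainder $g=u-\Pi u-w=(I-\Pi)(u-v)$ satisfies
\[
r\|g\|_{L^p(\Omega)}+m_p(g,r)\le3\|g\|_{L^p(\Omega)}\le C\|G_ru\|_{L^p(\Omega)}.
\]
Adding the last two estimates proves the theorem.
\end{proof}

Because the constants do not depend on $r$, the inequalities can be integrated against any weight. For a radial Borel function $\rho\ge0$ on $\R^d$ and a field $u$ on $U$, put
\[
[u]_\rho^p=\int_U\int_U\rho(y-x)|\cD u(x,y)|^p\dd y\dd x,
\qquad
|u|_\rho^p=\int_U\int_U\rho(y-x)|u(y)-u(x)|^p\dd y\dd x.
\]

\begin{corollary}\label{cor:kernels}
Let $1<p<\infty$ and $u\in L^p(U;\R^d)$. If $U$ is $\R^d$ or an epigraph, then $|u|_\rho\le C[u]_\rho$. If $U$ is a bounded Lipschitz domain, then
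\[
|u|_\rho^p\le C\,[u]_\rho^p+C\,\|u\|_{L^p(U)}^p\int_{\R^d}\min\{1,|h|^p\}\rho(h)\dd h,
\]
and $|u-\Pi u|_\rho\le C[u]_\rho$ whenever $\rho$ vanishes outside $B_{r_0}$. In each case $C$ depends only on $p$ and $U$.
\end{corollary}

\begin{proof}
Jensen's inequality and polar coordinates give $\int\rho(h)\|G_{|h|}u\|_{L^p(U)}^p\dd h\le[u]_\rho^p$. Also $|u|_\rho^p=\int\rho(h)\|\delta_hu\|_{L^p(U_h)}^p\dd h$. The first and last assertions follow from Theorems \ref{thm:epi} and \ref{thm:bounded} with $r=|h|$. For the remaining one, use Theorem \ref{thm:bounded} and $\|\delta_h\Pi u\|_{L^p}\le C|h|\|u\|_{L^p}$ when $|h|\le r_0$, and use $\|\delta_hu\|_{L^p}\le2\|u\|_{L^p}$ when $|h|>r_0$.
\end{proof}

\section{An application of the inequality to structure functions}\label{sec:app}

We begin by transferring Theorem \ref{thm:epi} to homogeneous fields.

\begin{lemma}\label{lem:transfer}
Let $1<p<\infty$ and $r>0$, and let $u$ be a homogeneous field on $\R^d$ with $\E|u(0)|^p<\infty$. Suppose that $\E\,(G_ru(x))^p\le A$ for almost every $x$. Then
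\[
\E|u(h)-u(0)|^p\le\big(C(d)\bar p\big)^pA\qquad\text{for all }|h|\le r.
\]
\end{lemma}

\begin{proof}
For $R>r$ let $u_R=\one_{B_R}u$, which almost surely lies in $L^p(\R^d;\R^d)$. On $B_{R-r}$ we have $\delta_hu_R=\delta_hu$ and $G_ru_R=G_ru$. Outside $B_{R+r}$ we have $G_ru_R=0$. At every point, $\E\,(G_ru_R)^p\le2^p\E|u(0)|^p$. Applying Theorem \ref{thm:epi} to $u_R$ and taking expectations, we obtain
\[
|B_{R-r}|\,\E|u(h)-u(0)|^p\le\big(C(d)\bar p\big)^p\Big(|B_{R-r}|\,A+2^p\,|B_{R+r}\setminus B_{R-r}|\,\E|u(0)|^p\Big).
\]
Divide by $|B_{R-r}|$ and let $R\to\infty$.
\end{proof}

The symmetry between $S_p^\parallel$ and $S_p^\perp$ becomes visible on planes. Let $J$ be the rotation of $\R^2$ by $\pi/2$. For a homogeneous field $u$ on $\R^d$ and $Q\in O(d)$, define a homogeneous field on $\R^2$ by
\[
w_Q(z)=\big(u(Qz)\cdot Qe_1,\ u(Qz)\cdot Qe_2\big).
\]
Here $\R^2$ is identified with the span of $e_1$ and $e_2$. For a unit vector $\omega\in\R^2$, the pair $(Q\omega,QJ\omega)$ has the same law under Haar measure as $(Qe_1,Qe_2)$. Hence, for all $z\in\R^2$,
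\begin{equation}\label{eq:planes}
\int_{O(d)}\E|\delta_{r\omega}w_Q(z)\cdot\omega|^p\dd Q=S_p^\parallel(r),
\qquad
\int_{O(d)}\E|\delta_{r\omega}w_Q(z)\cdot J\omega|^p\dd Q=S_p^\perp(r).
\end{equation}
Replacing $w_Q$ by $Jw_Q$ exchanges the two right-hand sides.

\begin{proof}[Proof of Theorem \ref{thm:sf}]
(a) Let $w$ be $w_Q$ or $Jw_Q$. By Jensen's inequality and homogeneity, Lemma \ref{lem:transfer} applies to $w$ in dimension two with $A=\int_{\mathbb S^1}\E|\delta_{r\omega}w(0)\cdot\omega|^p\dd\sigma(\omega)$. It gives
\[
\E|\delta_{re_1}w(0)\cdot e_2|^p\le\big(C(2)\bar p\big)^p\int_{\mathbb S^1}\E|\delta_{r\omega}w(0)\cdot\omega|^p\dd\sigma(\omega).
\]
Integrate in $Q$ and use \eqref{eq:planes}. The choice $w=w_Q$ yields the second inequality in \eqref{eq:sf}, and $w=Jw_Q$ yields the first.

(b) A locally integrable divergence-free field satisfies $\int_{\Sph}u(x+r\omega)\cdot\omega\dd\sigma=0$ for almost every $x$. This follows from the divergence theorem applied to its mollifications. Also $\int_{\Sph}u(x)\cdot\omega\dd\sigma=0$. Thus $\omega\mapsto\cD u(x,x+r\omega)$ has mean zero, and its positive and negative parts have the same integral. Almost surely, for almost every $x$, we therefore have
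\[
G_ru(x)=2\int_{\Sph}\big(\cD u(x,x+r\omega)\big)_+\dd\sigma
=2\int_{\Sph}\big(\cD u(x,x+r\omega)\big)_-\dd\sigma.
\]
By Fubini's theorem and Jensen's inequality, Lemma \ref{lem:transfer} applies with $A=2^p\min\{S_p^+(r),S_p^-(r)\}$. This proves \eqref{eq:onesided}. Its left side dominates all four structure functions, so the last assertion follows from \eqref{eq:onesided} and (a).
\end{proof}

Part (b) depends on the fact that $G_r$ is an $L^1$ average over directions. An $L^p$ average would not have been enough.

For $p<1$ we cannot estimate averages of translates, and we use a finite identity instead. It expresses the rigidity of three equilateral triangles in a row, the truss that engineers name after Warren. Rigid frameworks with bars of one length are familiar from the theorem of Beckman and Quarles \cite{BQ}.

\begin{lemma}\label{lem:truss}
Let $a_\pm=(\pm1,0)$ and $b_\pm=(\pm\frac12,\frac{\sqrt3}2)$. For every map $w:\R^2\to\R^2$,
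\begin{multline}\label{eq:truss}
\sqrt3\,\big(w(a_+)-2w(0)+w(a_-)\big)\cdot e_2\\
=\sum_\pm\Big(\cD w(0,a_\pm)+2\,\cD w(0,b_\pm)-2\,\cD w(a_\pm,b_\pm)\Big)-2\,\cD w(b_+,b_-).
\end{multline}
Each of the seven pairs on the right is at distance one.
\end{lemma}

\begin{proof}
The statement on distances is clear. On the right side, the vector that multiplies $w(a_\pm)$ is $a_\pm-2(a_\pm-b_\pm)=\sqrt3\,e_2$. The vector that multiplies $w(b_\pm)$ is $2b_\pm-2(b_\pm-a_\pm)-2(b_\pm-b_\mp)=0$. The vector that multiplies $w(0)$ is $-(a_++a_-)-2(b_++b_-)=-2\sqrt3\,e_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We pass from second differences to first differences by Marchaud's argument \cite{Marchaud}. Let $w(z)=w_Q(rz)$ and write
\[
\big(w(a_+)-w(0)\big)\cdot e_2=\tfrac12\big(w(a_+)-w(a_-)\big)\cdot e_2+\tfrac12\big(w(a_+)-2w(0)+w(a_-)\big)\cdot e_2.
\]
By \eqref{eq:truss}, the last term is a combination of seven projected differences of $w$ of length one. Its coefficients have modulus at most $1/\sqrt3$. The functional $X\mapsto(\int\E|X|^p\dd Q)^{q/p}$ is subadditive and homogeneous of degree $q$. Applying it and using \eqref{eq:planes}, we get
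\[
S_p^\perp(r)^{q/p}\le2^{-q}S_p^\perp(2r)^{q/p}+7\,S_p^\parallel(r)^{q/p}.
\]
The function $S_p^\perp$ is bounded, since $\E|u(0)|^p<\infty$. Iteration therefore gives \eqref{eq:all}. The choice $w(z)=Jw_Q(rz)$ gives the inequality with $\parallel$ and $\perp$ exchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
For $p>1$ the assertions follow at once from Theorem \ref{thm:sf}. Let $p\le1$ and $0\le\zeta<p$. Suppose that $S_p^\parallel(r)\le Ar^\zeta$ for all $u\in\mathcal U$ and $\eta_u<r\le1$. Since $S_p^\parallel\le2\E|u(0)|^p$, we can increase $A$ so that this bound holds for all $r>\eta_u$. Then \eqref{eq:all} gives
\[
S_p^\perp(r)\le7Ar^\zeta\sum_{j=0}^\infty2^{-j(p-\zeta)}\qquad\text{for all }r>\eta_u.
\]
Hence $\zeta_p^\perp\ge\min\{\zeta_p^\parallel,p\}$. The same argument applies with $\parallel$ and $\perp$ exchanged.
\end{proof}

We close with a consequence for the Euler equations. Onsager's condition for energy conservation need only be checked for one sign of the longitudinal increment, along one sequence of separations.

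\begin{corollary}
Let $u\in L^3((0,T)\times\mathbb T^d;\R^d)$ be a weak solution of the incompressible Euler equations, and let $S_3^\pm(t,r)$ be the structure functions of $u(t,\cdot)$. Suppose that, for one of the two signs,
\[
\liminf_{r\to0}\frac1r\int_0^TS_3^\pm(t,r)\dd t=0.
\]
Then $\|u(t,\cdot)\|_{L^2}$ agrees with a constant for almost every $t$.
\end{corollary}

\begin{proof}
Let $u^r$ be the spatial mollification of $u$ at scale $r$, with kernel supported in $B_r$. The commutator estimate of Constantin, E and Titi \cite{CET} gives
\[
\Big|\frac{\mathrm d}{\mathrm dt}\,\frac12\|u^r\|_{L^2}^2\Big|
=\Big|\int_{\mathbb T^d}\big((u\otimes u)^r-u^r\otimes u^r\big):\nabla u^r\dd x\Big|
\le\frac Cr\sup_{|h|\le r}\|\delta_hu(t,\cdot)\|_{L^3}^3.
\]
By \eqref{eq:onesided}, the right side tends to zero in $L^1(0,T)$ along a sequence $r\to0$. Also $\|u^r\|_{L^2}^2\to\|u\|_{L^2}^2$ in $L^1(0,T)$. Thus the distributional derivative of $\|u\|_{L^2}^2$ vanishes.
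\end{proof}

\appendix
\section{Technical lemmas}

The first lemma was used in the proof of Lemma \ref{lem:mixed}. It is the step of Section \ref{sec:epi} that fails when $d=1$.

\begin{lemma}\label{lem:walk}
Let $d\ge2$ and $R>0$, and let $\Sigma\subset\Sph$ be nonempty and relatively open. Let $a_1,b_1,a_2,b_2,\dots$ be independent and uniform on $\Sigma$. For every sufficiently large even $N$, the law of $\sum_{j=1}^N(a_j-b_j)$ dominates a positive multiple of Lebesgue measure on $B_R$.
\end{lemma}

\begin{proof}
Choose $a,b\in\Sigma$ with $a\ne\pm b$, and let $z=a-b$. At $(a,b)$, the differential of the subtraction map $\Sigma\times\Sigma\to\R^d$ has range $a^\perp+b^\perp=\R^d$. In suitable local coordinates this map is therefore a projection. By Fubini's theorem, the law $\lambda$ of $a_1-b_1$ satisfies $\lambda\ge c\,\one_{z+B_\varepsilon}\dd x$ for some $c,\varepsilon>0$.

Since $\lambda$ is symmetric, the same bound holds with $-z$ in place of $z$. Using each bound $N/2$ times gives $\lambda^{*N}\ge c^N(\one_{B_\varepsilon})^{*N}\dd x$. The function $(\one_{B_\varepsilon})^{*N}$ is continuous and positive on $B_{N\varepsilon}$, so it suffices to take $N\varepsilon>R$.
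\end{proof}

The second lemma shows that the restrictions in Theorem \ref{thm:sf} and Corollary \ref{cor:exp} are needed.

\begin{lemma}\label{lem:sharp}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] There are an incompressible homogeneous field and $c=c(d)>0$ such that, for all large $p$, $\lim_{r\to0}S_p^\perp(r)/S_p^\parallel(r)\ge(cp)^p$.
\item[(ii)] There is no constant $C$ such that $S_1^\perp(r)\le CS_1^\parallel(r)$ for all smooth periodic fields and all $r>0$.
\item[(iii)] For $0<p<1$ there is a bounded incompressible homogeneous field with $\zeta_p^\perp=p$ and $\zeta_p^\parallel\ge1$, where the inner scale is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we take a field supported in $\overline B_1$, extend it with period $4$ in each variable, and translate it at random. A random rotation would also make it isotropic, without changing its structure functions. If $u\in W^{1,p}$ with $p\ge1$, then as $r\to0$,
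\begin{equation}\label{eq:limit}
\frac{S_p^\parallel(r)}{r^p}\to4^{-d}\int_{B_1}\!\int_{O(d)}|e(u)Qe_1\cdot Qe_1|^p\dd Q\dd x,
\qquad
\frac{S_p^\perp(r)}{r^p}\to4^{-d}\int_{B_1}\!\int_{O(d)}|\nabla u\,Qe_1\cdot Qe_2|^p\dd Q\dd x.
\end{equation}
Note that $W\mapsto\int|WQe_1\cdot Qe_2|\dd Q$ is a norm on the skew-symmetric matrices. Fix a skew-symmetric matrix $A\ne0$.

(i) Let $u(x)=\log(1/|x|)\,Ax$ in $B_1$. Then $\nabla u=\log(1/|x|)A-|x|^{-2}Ax\otimes x$. Hence $\operatorname{div}u=0$, and $e(u)$ is bounded and not identically zero. On the other hand, $\|\log(1/|x|)\|_{L^p(B_1)}\ge p\,|B_{e^{-p}}|^{1/p}\ge c(d)p$. The assertion follows from \eqref{eq:limit}.

(ii) By \eqref{eq:limit}, such an estimate would give $\|\nabla u\|_{L^1}\le C\|e(u)\|_{L^1}$ for all $u\in C_c^\infty(B_1;\R^d)$. This is false by Ornstein's theorem \cite{Ornstein}.

(iii) Let $u(x)=\one_{B_1}(x)Ax$. This field is divergence-free, because $Ax$ is divergence-free and tangent to $\partial B_1$. Its projected difference vanishes unless exactly one of the two points lies in $B_1$, so $S_p^\parallel(r)\le Cr$. Pairs with both points in $B_1$ contribute a quantity comparable to $r^p$ to $S_p^\perp(r)$. Thus $cr^p\le S_p^\perp(r)\le C(r^p+r)$ for small $r$.
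\end{proof}

\end{document}
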